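\documentclass[11pt, oneside]{amsart}
\usepackage{amsmath,amsthm,amssymb,geometry,hyperref}
\usepackage[parfill]{parskip}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\G}{\mathbf G}
\newcommand{\g}{\mathfrak g}
\newcommand{\tor}{\mathfrak t}
\newcommand{\E}{\mathcal E}
\DeclareMathOperator{\PMod}{PMod}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\PSL}{PSL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\SU}{SU}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\tw}{tw}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{fact}[thm]{Fact}
\newtheorem{thma}{Theorem}
\renewcommand{\thethma}{\Alph{thma}}
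\newtheorem{cora}[thma]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{claim}[thm]{Claim}
\numberwithin{equation}{section}
\newenvironment{proofclaim}{\begin{proof}\renewcommand{\qedsymbol}{$\lozenge$}}{\end{proof}}

\title[Totally elliptic representations in arbitrary rank]{Totally elliptic representations and their mapping class group orbit closures in arbitrary rank}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider Zariski dense surface group representations into a complex simple Lie group of any rank, with elliptic peripheral monodromy and with many punctures compared to the group. We prove that such a representation is totally elliptic if and only if its mapping class group orbit is bounded, if and only if it lies in a relatively compact component of the character variety of a real form. The orbit closure then contains this component and carries a unique invariant probability measure.
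\end{abstract}

\maketitle

\section{Introduction}

\subsection{Motivations and results}
Deroin and Tholozan found Zariski dense representations of punctured sphere groups into $\PSL_2\R$ that behave like unitary ones~\cite{DT}. These \emph{DT representations} send every simple closed curve to an elliptic element, and they fill compact components of relative character varieties. Maret showed that the first property essentially characterizes them among non-unitary representations~\cite{Ma}. Bouilly--Faraco--Maret showed that their infinite mapping class group orbits are dense in their components~\cite{BFM}.

Compact components also exist in higher rank. Besides the moduli spaces of unitary representations, there are the components of Tholozan--Toulisse~\cite{TT} and Feng--Zhang~\cite{FZ} for Hermitian Lie groups. Two questions follow. Do compact components account for all totally elliptic representations? And, as in Goldman's problem~\cite[Problem~2.7]{Go06}, which of their orbits are dense? We answer both for Zariski dense representations into any simple group, provided the surface has enough punctures.

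Let $\G$ be a connected complex simple Lie group with trivial center. We regard it as a subgroup of $\GL(\g)$, where $\g$ is its Lie algebra, so traces and eigenvalues always refer to the adjoint representation. An element has \emph{unitary spectrum} if its eigenvalues have modulus one. It is \emph{elliptic} if it is also diagonalizable.

Let $\Sigma$ be a closed connected oriented surface of any genus with $n$ points removed. We assign a nontrivial elliptic conjugacy class of $\G$ to each puncture. Let $X$ be the space of conjugacy classes of \emph{Zariski dense} representations $\pi_1\Sigma\to\G$ with these peripheral classes. The pure mapping class group $\PMod(\Sigma)$ acts on $X$. We use the following terms.
\begin{itemize}
\item A representation is \emph{totally elliptic} if the image of every simple closed curve has unitary spectrum.
\item A subset of $X$ is \emph{bounded} if it is relatively compact in the full character variety.
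\item A \emph{real component} is a connected component of the set of points of $X$ that take values in a real form of $\G$. There are finitely many of them. Each is a symplectic manifold, and its volume is called the \emph{Goldman measure}.
\end{itemize}

\begin{thma}\label{thmA}
There is an integer $n_0(\G)$, independent of the genus and of the peripheral classes, such that for $n\geq n_0(\G)$ the following conditions on $[\rho]\in X$ are equivalent:
\begin{enumerate}
\item $\rho$ is totally elliptic;
\item the $\PMod(\Sigma)$-orbit of $[\rho]$ is bounded;
\item $[\rho]$ lies in the support of a $\PMod(\Sigma)$-invariant probability measure on $X$;
\item $[\rho]$ lies in a bounded real component.
\end{enumerate}
\end{thma}

\begin{thma}\label{thmB}
Let $n\geq n_0(\G)$ and let $Z$ be the union of the $\PMod(\Sigma)$-translates of a bounded real component. Every orbit in $Z$ is dense in $Z$. The Goldman measure of $Z$ is finite, and its normalization is the only invariant probability measure on $Z$. Every ergodic invariant probability measure on $X$ is of this form.
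\end{thma}

No genericity is required of the peripheral classes, which may for instance have finite order. For compact groups, the first assertion of Theorem~\ref{thmB} reads as follows.

\begin{cora}\label{corC}
Let $G$ be the compact form of $\G$ and let $n\geq n_0(\G)$. If $\rho\colon\pi_1\Sigma\to G$ has dense image and is nontrivial at every puncture, then the orbit of $[\rho]$ is dense in its connected component of the relative $G$-character variety.
\end{cora}

For generic peripheral classes on a sphere, Zariski density is automatic in type~A.

\begin{cora}\label{corD}
Let $\Sigma$ be a sphere with $n\geq n_0(\PGL_{p+q}\C)$ punctures. Fix peripheral classes in $\mathrm U(p,q)$ with eigenvalues $e^{2\pi i\theta_{jk}}$, where $\theta_{jk}\in\R/\Z$. Assume that every integral linear relation among the $\theta_{jk}$ is a multiple of $\sum_{j,k}\theta_{jk}=0$. Then $\PMod(\Sigma)$ acts minimally and uniquely ergodically on every compact component of the relative $\mathrm U(p,q)$-character variety.
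\end{cora}

This covers moduli spaces of parabolic bundles of any rank ($q=0$), and the Tholozan--Toulisse components with such parameters.

Some lower bound on $n$ is needed. Theorem~\ref{thmA} fails for a pair of pants, where every point of $X$ is totally elliptic. Theorem~\ref{thmB} fails for certain DT components of $6$-punctured spheres, which contain finite orbits~\cite{BrM}. Our value of $n_0(\G)$ is effective but very large, and we make no claim below it. In particular, we do not recover the results of~\cite{BFM,Ma} for small~$n$.

\subsection{Related results}
Earlier results of this kind concern $2\times2$ matrices. For the $4$-punctured sphere, Cantat--Loray proved that an infinite bounded orbit in a relative $\SL_2\C$-character variety is dense in the compact real component~\cite[Theorem~C]{CL}. Cantat--Dupont--Martin-Baillon classified the invariant and stationary measures in that case~\cite{CDM}. In positive genus, bounded $\SL_2\C$-orbits were determined by Biswas--Gupta--Mj--Whang~\cite{BGMW}. Orbit closures for $\SU(2)$ are due to Previte--Xia~\cite{PX} and Golsefidy--Tamam~\cite{GT}. Invariant measures on DT components were classified by Bouilly--Maret~\cite{BoM}.

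Finite orbits have received separate attention. Lam--Landesman--Litt~\cite{LLL} and Bronstein--Maret~\cite{BrM} proved that a Zariski dense $\SL_2\C$-representation of a sphere with seven or more non-scalar punctures has infinite orbit. In higher rank, Landesman--Litt classified finite orbits when the genus is large~\cite{LL}, and Bronstein--Le Fils--Maret studied fixed points for $\mathrm{PU}(2,1)$~\cite{BLM}.

The principle that braid orbits become as large as possible when there are many punctures goes back to the Conway--Parker theorem for finite groups (see the appendix of~\cite{FV}). For $\Aut(F_n)$ acting on representations into a compact group, a classification for large $n$ was obtained by Cantat--Dupont--Martin-Baillon (see~\cite[Section~1.1]{BoM}).

\subsection{Some ideas about the proof}
Since Goldman's work~\cite{Go97}, the basic tool has been that the powers of a Dehn twist along an elliptic curve fill out a torus of twist deformations. To deduce density, one needs an irrationality statement and a transversality statement, as in~\cite{CL,BFM}. In higher rank, a twist of infinite order may fill only a subtorus, and this subtorus varies with the curve.

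We do not try to determine these subtori. Suppose that $v$ is tangent to an orbit closure and that $w$ is symplectically orthogonal to it. We show that the variations of the eigenvalues of a simple closed curve along $v$ and along $w$ are orthogonal for the Killing form. This is a polynomial identity that depends only on $\G$. On the other hand, with many punctures, simple closed curves satisfy no such identity (Corollary~\ref{cor:escape}). Hence $v=0$ or $w=0$. The same corollary produces the real form and a twist of infinite order.

It follows that the orbit closure of a totally elliptic representation contains a whole real component. Traces of simple closed curves need not control the other traces in higher rank, so boundedness requires a further argument. We show that restrictions to large subsurfaces have bounded deformation spaces. This forces their Higgs fields to be nilpotent, and the Ahlfors--Schwarz lemma then gives uniform bounds.

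\subsection{Organization of the paper}
Section~\ref{sec:background} collects standard material. Section~\ref{sec:simple} proves the statements about simple closed curves. Orbit closures are determined in Section~\ref{sec:density} and shown to be bounded in Section~\ref{sec:bounded}. Section~\ref{sec:measures} treats invariant measures and completes the proofs.

\section{Background on relative character varieties}\label{sec:background}

\subsection{Overview}
We recall what we need about Zariski density, real components and twists. Nothing in this section requires $n$ to be large. We write $\pi=\pi_1\Sigma$ and $N=\dim\G$. We denote the rank of $\G$ by $\ell$, the Killing form by $\langle\,,\rangle$, and the genus of $\Sigma$ by $h$.

\subsection{Zariski density}

\begin{lem}\label{lem:W}
There is a finite-dimensional representation $W$ of $\G$ such that a subgroup of $\G$ is Zariski dense if and only if it spans the same subalgebra of $\End(W)$ as $\G$.
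\end{lem}
\begin{proof}
By Jordan's theorem, irreducible representations of finite subgroups of $\GL(\g)$ have bounded dimension. Take an irreducible representation $W'$ of $\G$ of larger dimension and put $W=\g\oplus W'$. A subgroup with the same span as $\G$ is irreducible on $W'$, hence infinite. It is also irreducible on $\g$, so the Lie algebra of its Zariski closure is $\g$. The converse is clear.
\end{proof}

In particular, Zariski density is a Zariski open condition on representations. We also use the following form of Goursat's lemma.

\begin{fact}\label{fact:goursat}
If $\rho,\rho'\colon\pi\to\G$ are Zariski dense, then the Zariski closure of the image of $(\rho,\rho')$ is either $\G\times\G$ or the graph of an automorphism of $\G$. In the second case, $\rho(a)$ and $\rho'(a)$ have the same eigenvalues for every $a\in\pi$.
\end{fact}

\subsection{The variety $X$}\label{sec:X}
Let $C_1,\dots,C_n$ be the peripheral classes. They are closed, being semisimple. The representations with these classes form the fiber $R$ over $1$ of the map
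\begin{equation}\label{eq:product}
\G^{2h}\times C_1\times\dots\times C_n\to\G,\qquad (a_i,b_i,c_j)\mapsto\prod[a_i,b_i]\prod c_j .
\end{equation}
This map is a submersion at every tuple with finite centralizer, and the same holds for its analogue over a real form. At such tuples, $R$ is smooth of dimension
\[
e=(2h-1)N+\sum\dim C_j.
\]
The group $\G$ acts freely and properly on the Zariski dense locus of $R$. The quotient $X$ is a smooth variety, and $T_{[\rho]}X$ is the subspace of $H^1(\pi,\g_\rho)$ of classes that vanish on peripheral subgroups. It carries Goldman's symplectic form $\omega$, which is $\PMod(\Sigma)$-invariant. The pullback of $\omega$ to $R$ is the restriction of a holomorphic $2$-form defined on the whole source of~\eqref{eq:product}. See~\cite{GHJW,AMM}.

By~\cite{Pr,Ra,Vi}, a subset of $X$ is bounded if and only if the traces of all words of length at most $N^2$ in a fixed generating set of $\pi$ are bounded on it. By Kempf--Ness theory~\cite{KN}, it is then the image of a relatively compact subset of $R$.

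We say that a connected subsurface $S\subset\Sigma$ is \emph{dense} for $\rho$ if $\rho(\pi_1S)$ is Zariski dense.

\begin{lem}\label{lem:count}
If $S$ contains $m$ punctures, then the representations in $R$ for which $S$ is not dense form a subvariety of dimension at most $e+2N-m$.
\end{lem}
\begin{proof}
Choose the generators in~\eqref{eq:product} so that $m$ of the peripheral ones lie in $\pi_1S$. A proper algebraic subgroup of $\G$ is reductive (possibly finite) or lies in a proper parabolic subgroup. These two kinds of subgroups fall into countably many conjugacy classes. Let $H$ be one of them. Each $C_j$ is irreducible and generates $\G$, so $\dim(C_j\cap H)<\dim C_j$. The tuples whose $m$ chosen entries lie in a common conjugate of $H$ thus form a constructible set of dimension at most $N+2hN+\sum\dim C_j-m=e+2N-m$. A complex variety covered by countably many such sets obeys the same bound.
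\end{proof}

\subsection{Real components}\label{sec:real}
A Chevalley basis of $\g$ defines $\G$ over $\Q$. Thus every field automorphism $\sigma$ of $\C$ transforms a Zariski dense representation $\rho$ into another one, $\rho^\sigma$.

Let $X_\R\subset X$ be the set of points at which all traces are real. If $[\rho]\in X_\R$, then Fact~\ref{fact:goursat} applied to $(\rho,\bar\rho)$ gives an antiholomorphic automorphism $\iota$ of $\G$ that fixes $\rho(\pi)$ pointwise. By Zariski density, $\iota$ is unique and is an involution. So $\rho$ takes values in the real form $G=\G^\iota$. Conversely, elements of real forms have real traces.

The involution $\iota$ preserves each $C_j$. It induces an antiholomorphic involution of $X$ which depends only on its class modulo inner automorphisms. Hence $X_\R$ is the disjoint union of the fixed sets of finitely many antiholomorphic involutions. In particular, it is a closed, semialgebraic, real-analytic submanifold with $T_xX=T_xX_\R\otimes\C$. Its connected components are the real components. We record two consequences.
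\begin{itemize}
\item A nowhere dense complex subvariety of $X$ meets $X_\R$ in a nowhere dense subset.
\item The Zariski dense $G$-valued points of $R$ form a principal $G$-bundle over a union of real components. Indeed, their image is open in $X_\R$, and the images for two real forms are equal or disjoint.
\end{itemize}

\subsection{Regular elements and twists}\label{sec:twists}
For $g\in\G$, write $\det(z-g)=(z-1)^\ell P_g(z)$. We call $g$ \emph{regular} if the roots of $P_{g^2}$ are pairwise distinct and different from $1$. This is stronger than the usual notion. It amounts to $\Delta(g)\neq0$ for a nonzero polynomial function $\Delta$ on $\G$.

A regular element $g$ lies in a unique maximal torus $T_g$, whose Lie algebra $\tor_g$ is the fixed space of $g$. The values $\alpha(g)$ of the roots are distinct, and \emph{no two eigenvalues of $g$ are opposite}. The orthogonal projection $p_g\colon\g\to\tor_g$ satisfies
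\begin{equation}\label{eq:projection}
P_g(g)=P_g(1)\,p_g .
\end{equation}
We write $T_g^c$ for the maximal compact subgroup of $T_g$.

Let $\gamma$ be a separating simple loop through the base point. Its two sides give a splitting $\pi=\pi'*_{\langle\gamma\rangle}\pi''$.

\begin{defn}
The loop $\gamma$ is \emph{wide} for $\rho$ if both of its sides are dense. It is \emph{good} for $\rho$ if it is wide and $\rho(\gamma)$ is regular.
\end{defn}

Both conditions are Zariski open. Applying the submersion property of~\eqref{eq:product} to each side gives the following.

\begin{fact}\label{fact:submersion}
The map $R\to\G$, $\rho\mapsto\rho(\gamma)$, is a submersion wherever $\gamma$ is wide.
\end{fact}

If $s$ commutes with $\rho(\gamma)$, the \emph{twist} of $\rho$ by $s$ is the representation equal to $s\rho s^{-1}$ on $\pi'$ and to $\rho$ on $\pi''$. The powers of the Dehn twist $\tau_\gamma$ are the twists by the powers of $\rho(\gamma)$. When $\gamma$ is good, differentiating in $s$ gives a linear map
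\[
\tw_\gamma\colon\tor_{\rho(\gamma)}\to T_{[\rho]}X .
\]
It is injective, because neither side fixes a nonzero vector of $\g$.

For a cocycle $v$, put $v_\gamma=p_{\rho(\gamma)}(v(\gamma))$. This depends only on the cohomology class of $v$, and it is the first variation of the conjugacy class of $\rho(\gamma)$. Goldman's duality formula~\cite{Go86} says that, for a suitable normalization of $\omega$,
\begin{equation}\label{eq:duality}
\omega(\tw_\gamma\xi,w)=\pm\langle\xi,w_\gamma\rangle\qquad\text{for all }\xi\in\tor_{\rho(\gamma)},\ w\in T_{[\rho]}X.
\end{equation}

\section{Irrationality and transversality via simple loops}\label{sec:simple}

\subsection{Overview}
We first show that, with many punctures, simple loops have the same linear span as the whole group (Theorem~\ref{thm:span}). We deduce that they escape any fixed hypersurface (Corollary~\ref{cor:escape}), and we apply this three times in Section~\ref{sec:three}.

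\subsection{Strings}
Consider a disk with $m$ holes, based on its outer boundary, with standard generators whose product is the outer boundary. A \emph{string} is the image $(x_1,\dots,x_m)\in\pi^m$ of these generators under an orientation-preserving based embedding into $\Sigma$. It is \emph{peripheral} if each hole is filled in $\Sigma$ by a once-punctured disk. We use three elementary properties.
\begin{enumerate}
\item[(S1)] Deleting entries of a string gives a string. So does applying a Hurwitz move $(x,y)\mapsto(y,y^{-1}xy)$ or $(x,y)\mapsto(xyx^{-1},x)$ to adjacent entries. These moves permute the holes.
\item[(S2)] If $\mathbf x$ is a peripheral string, then $\pi$ is generated by its entries and by elements $z$ such that $(\mathbf x,z)$ is a string.
\item[(S3)] If $(\mathbf x,\mathbf y)$ is a peripheral string, then the product of the entries of $\mathbf x$ is a separating simple loop. The entries of $\mathbf x$ lie in the group of one side, and those of $\mathbf y$ in the group of the other.
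\end{enumerate}
For (S2), consider the complement of the punctured disk spanned by $\mathbf x$. Its fundamental group is generated by simple loops. Attaching a band along one of them, suitably oriented, adds a last hole.

\subsection{The span of simple loops}
All algebras and subalgebras below are unital. In finite dimension, a subalgebra that contains an invertible element also contains its inverse.

\begin{thm}\label{thm:span}
Let $A$ be a complex algebra of dimension $d$ and let $r\colon\pi\to A^\times$ be a homomorphism. Assume that the image of each peripheral conjugacy class generates $A$. If $n\geq(2^d(d+1))^d$, then $A$ is spanned by the elements $r(\gamma)$, where $\gamma$ runs over the separating simple loops such that $r(\pi')$ and $r(\pi'')$ both generate $A$.
\end{thm}
\begin{proof}
A \emph{block} is a nonempty sequence of consecutive entries of a string. Its \emph{algebra} is the subalgebra generated by the images of its entries. Put $L=2^d(d+1)$.

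\begin{claim}\label{claim:start}
There is a peripheral string made of $L$ blocks with the same algebra.
\end{claim}
\begin{proofclaim}
We show by induction on $j$ that a string of length $L^j$ whose algebra has dimension at most $j$ contains $L$ consecutive blocks with the same algebra. Cut it into $L$ blocks of length $L^{j-1}$. If each has the same algebra as the whole string, we are done. This is always the case when $j=1$. Otherwise, one block has an algebra of dimension at most $j-1$, and we apply the induction hypothesis to it. Now take $j=d$.
\end{proofclaim}

\begin{claim}\label{claim:grow}
Suppose that a peripheral string is made of $2k$ blocks with the same algebra $K\neq A$. Then there is a peripheral string made of $k$ blocks with the same algebra $K'\supsetneq K$.
\end{claim}
\begin{proofclaim}
Let $(B_1,\dots,B_{2k})$ be the string. The algebra $K$ contains the image of a peripheral element, but not all of its conjugates. So $r(\pi)$ does not normalize $K$. The entries of the string do normalize $K$. By (S2), there is a string $(B_1,\dots,B_{2k},z)$ such that $K^z=r(z)^{-1}Kr(z)$ differs from $K$. Since $K$ and $K^z$ have equal dimension, they generate an algebra $K'\supsetneq K$.

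Move $z$ to the left across the last $k$ blocks, then delete it. This gives the peripheral string
\[
(B_1,\dots,B_k,B_1',\dots,B_k'),\qquad B_i'=z^{-1}B_{k+i}z .
\]
For $i=1,\dots,k$ in turn, move $B_i'$ to the left across $B_{i+1},\dots,B_k$, using the move that leaves those blocks unchanged. If $u_i$ is the product of the entries of $B_{i+1},\dots,B_k$, the result is
\[
(B_1,\ u_1B_1'u_1^{-1},\ \dots,\ B_k,\ u_kB_k'u_k^{-1}).
\]
The algebra of the pair $(B_i,u_iB_i'u_i^{-1})$ is generated by $K$ and $r(u_i)K^zr(u_i)^{-1}$. As $r(u_i)\in K^\times$, it equals $K'$.
\end{proofclaim}

Start from Claim~\ref{claim:start} and apply Claim~\ref{claim:grow} at most $d-1$ times. After deleting extra blocks, we obtain a peripheral string $(B_0,\dots,B_d)$ in which every block has algebra $A$.

Let $b$ be the product of the entries of $B_0$, and put $V_0=\C\,r(b)$. For $j=1,\dots,d-1$, we choose an entry $x_j$ of $B_j$ and put $V_j=V_{j-1}+V_{j-1}r(x_j)$. If $V_{j-1}\neq A$, then $V_{j-1}$ is not a right ideal, since it contains a unit. So we can choose $x_j$ with $V_j\neq V_{j-1}$. It follows that $V_{d-1}=A$. In other words, $A$ is spanned by the images of the loops
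\[
\gamma=b\,x_1^{\varepsilon_1}\cdots x_{d-1}^{\varepsilon_{d-1}},\qquad\varepsilon_j\in\{0,1\}.
\]
By (S1) and (S3), each of them is simple and separates $B_0$ from $B_d$.
\end{proof}

\begin{cor}\label{cor:escape}
Let $\mathbf H$ be a complex linear algebraic group with a surjection $\mathbf H\to\G$, and let $f$ be a nonzero polynomial function on $\mathbf H$. There is an integer $n(\mathbf H,f)$ with the following property. Suppose that $n\geq n(\mathbf H,f)$, that $r\colon\pi\to\mathbf H$ is Zariski dense, and that no peripheral element is mapped into a proper closed normal subgroup. Then $f(r(\gamma))\neq0$ for some loop $\gamma$ that is wide for the induced representation into $\G$.
\end{cor}
\begin{proof}
Choose a finite-dimensional representation of $\mathbf H$ that has $f$ as a matrix coefficient and has the space $W$ of Lemma~\ref{lem:W} as a summand. Let $A$ be the algebra spanned by $\mathbf H$ in this representation. Then $f$ is the restriction of a nonzero linear form on $A$.

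The image of a peripheral conjugacy class generates a group whose Zariski closure is normal in $\mathbf H$, hence equal to $\mathbf H$. So it generates $A$, and Theorem~\ref{thm:span} applies. The loops it provides are wide by Lemma~\ref{lem:W}.
\end{proof}

\subsection{Three applications}\label{sec:three}
We define $n_0(\G)$ as the maximum of $N^2+6N+3$ and of the integers $n(\mathbf H,f)$ for the following six pairs. The group $\G\times\G$ is mapped to its first factor.
\[
\begin{array}{ll}
\G\times\G, & f_1=\Tr g-\Tr g',\\[2pt]
\G\times\G, & f_2=\Delta(g)\,(\Tr g^4-\Tr g'^2),\\[2pt]
\G\times\G, & f_3=\Delta(g)\,(\Tr g^2-\Tr g'^2),\\[2pt]
\G, & f_4=\Delta(g)\,(\Tr g^4-\Tr g^2),\\[2pt]
\g\rtimes\G, & f_5=\Delta(g)\,\langle P_g(g)\xi,\xi\rangle,\\[2pt]
(\g\oplus\g)\rtimes\G,\qquad & f_6=\Delta(g)\,\langle P_g(g)\xi,\eta\rangle .
\end{array}
\]
\emph{From now on, we assume $n\geq n_0(\G)$.} In the next three lemmas, $[\rho]$ is any point of $X$.

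The hypothesis of Corollary~\ref{cor:escape} on peripheral elements will hold in each application. An element of $\G\times\G$ with two nontrivial coordinates lies in no proper normal subgroup. The same is true of an element of $\g^j\rtimes\G$ with nontrivial image in $\G$. Indeed, a normal subgroup containing it surjects onto $\G$, so it contains all commutators $(1-g)\xi$, and these generate $\g^j$.

\begin{lem}[Reality]\label{lem:real}
If $\rho(\gamma)$ has unitary spectrum for every wide loop $\gamma$, then $[\rho]\in X_\R$.
\end{lem}
\begin{proof}
The spectrum of an element of $\G$ is stable under inversion, with multiplicities. So $\Tr\rho(\gamma)$ is real for every wide $\gamma$. By Corollary~\ref{cor:escape} for $f_1$, the pair $(\rho,\bar\rho)$ is not Zariski dense in $\G\times\G$. Fact~\ref{fact:goursat} then shows that all traces of $\rho$ are real.
\end{proof}

The use of Selberg's lemma in the next proof comes from~\cite{CL,BFM}. The choice of Galois automorphisms is a classical device for locating torsion points, see~\cite{BS}.

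\begin{lem}[Irrationality]\label{lem:irrational}
There is a good loop $\gamma$ such that $\rho(\gamma)$ has infinite order.
\end{lem}
\begin{proof}
Good loops exist by Corollary~\ref{cor:escape} for $f_4$. Suppose that their images all have finite order. By Selberg's lemma, $\rho(\pi)$ has a torsion-free subgroup of finite index, so these orders have a least common multiple $m$.

Assume first that $4\nmid m$. Choose $\sigma\in\Aut(\C)$ that squares every root of unity whose order is odd and divides $m$. If $\gamma$ is good and $\lambda$ is an eigenvalue of $\rho(\gamma)$, then $\sigma(\lambda^2)=\lambda^4$. Hence
\[
\Tr\rho^\sigma(\gamma^2)=\Tr\rho(\gamma^4)\qquad\text{for every good }\gamma.
\]
If $(\rho,\rho^\sigma)$ is Zariski dense in $\G\times\G$, this contradicts Corollary~\ref{cor:escape} for $f_2$. Otherwise $\rho$ and $\rho^\sigma$ have the same traces, and it contradicts the corollary for $f_4$.

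Assume now that $4\mid m$. Then $1+m/2$ is prime to $m$. Choose $\sigma$ with $\sigma(\lambda)=\lambda^{1+m/2}=\pm\lambda$ for all $m$-th roots of unity $\lambda$. Then $\Tr\rho^\sigma(\gamma^2)=\Tr\rho(\gamma^2)$ for every good $\gamma$. By the corollary for $f_3$ and Fact~\ref{fact:goursat}, the spectrum of every element of $\rho(\pi)$ is $\sigma$-stable. By definition of $m$, there is a good $\gamma$ such that $\rho(\gamma)$ has an eigenvalue $\lambda$ with $\lambda^{m/2}=-1$. Then $\sigma(\lambda)=-\lambda$ is also an eigenvalue, which contradicts regularity.
\end{proof}

\begin{lem}[Transversality]\label{lem:transverse}
For any nonzero $v,w\in H^1(\pi,\g_\rho)$, there is a good loop $\gamma$ with $\langle v_\gamma,w_\gamma\rangle\neq0$.
\end{lem}
\begin{proof}
Suppose first that $v$ and $w$ are linearly independent. Representing them by cocycles, we get a homomorphism $r=(v,w,\rho)\colon\pi\to(\g\oplus\g)\rtimes\G$. The Zariski closure $H$ of its image surjects onto $\G$, so $H\cap(\g\oplus\g)$ is a $\G$-submodule.

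If this submodule were proper, it would lie in the kernel of a map $(\xi,\eta)\mapsto a\xi+b\eta$ with $(a,b)\neq(0,0)$. The image of $H$ in $\g\rtimes\G$ would then be the graph of an algebraic cocycle $\G\to\g$. Such a cocycle is a coboundary because $\G$ is reductive. This would give $av+bw=0$ in cohomology.

Hence $r$ is Zariski dense. Corollary~\ref{cor:escape} for $f_6$, together with~\eqref{eq:projection}, provides $\gamma$. If $v$ and $w$ are proportional, the same argument applies to $(v,\rho)$ and $f_5$.
\end{proof}

\section{Density of orbits}\label{sec:density}

\subsection{Overview}
We introduce a closed invariant set $\E$ that contains every point satisfying one of the conditions (1)--(3) of Theorem~\ref{thmA}. We then determine all orbit closures in $\E$.

\subsection{The elliptic locus}
A simple closed curve has a \emph{dense side} for $\rho$ if some component of its complement is dense. The curve may be non-separating. Let $\E\subset X$ be the set of points $[\rho]$ such that $\rho(\delta)$ has unitary spectrum for every simple closed curve $\delta$ with a dense side.

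The set $\E$ is invariant. It is closed, because having a dense side is an open condition. By Lemma~\ref{lem:real}, it is contained in $X_\R$.

\begin{lem}\label{lem:escape}
If $[\rho]\notin\E$, then there is a Dehn twist $\tau$ such that $\tau^k[\rho]$ leaves every bounded set as $k\to+\infty$.
\end{lem}
\begin{proof}
Let $\delta$ be a curve with a dense side such that $g=\rho(\delta)$ does not have unitary spectrum. Since $\det g=1$, it has eigenvalues both inside and outside the unit circle. Represent $\tau_\delta^k[\rho]$ by representations $\rho_k$ that agree with $\rho$ on the dense side. Suppose that a subsequence is bounded in $X$. The image of the dense side spans $\End(\g)$. Taking traces against it, we see that $\rho_k(a)$ is bounded along this subsequence for every $a\in\pi$.

If $\delta$ is non-separating then, for suitable orientations, a dual loop $a$ satisfies $\rho_k(a)=\rho(a)g^k$. This sequence tends to infinity, a contradiction.

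If $\delta$ is separating, let $\pi'$ be the group of the other side. We may orient $\delta$ so that $\rho_k=g^k\rho g^{-k}$ on $\pi'$. Let $\g^-\neq0$ be the sum of the generalized eigenspaces of $g$ for the eigenvalues of modulus less than one. For $\xi\in\g^-$ and $a\in\pi'$, the vectors $g^k\rho(a)\xi=\rho_k(a)g^k\xi$ tend to zero along the subsequence. So $\rho(\pi')$ preserves $\g^-$. The character $a\mapsto|\det\rho(a)|_{\g^-}|$ of $\pi'$ is trivial on commutators and on loops around punctures, hence on $\delta$. But its value on $\delta$ is less than one.
\end{proof}

\subsection{Constructing an open set}

\begin{thm}\label{thm:closure}
The closure in $X$ of the orbit of a point $x\in\E$ is the union of the translates of the real component of $x$.
\end{thm}
\begin{proof}
Let $Z\subset\E$ be the orbit closure. Among the connected embedded real-analytic submanifolds of $X_\R$ contained in $Z$, choose one, $Y$, of maximal dimension. We allow $Y$ to be a point and do not require it to be closed. Fix $y=[\rho]\in Y$.

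\begin{claim}\label{claim:subspace}
For every loop $\gamma$ that is good for $\rho$, there is a real subspace $\mathfrak k_\gamma\subset\tor_{\rho(\gamma)}$ such that
\[
\tw_\gamma(\mathfrak k_\gamma)\subset T_yY\qquad\text{and}\qquad v_\gamma\in\mathfrak k_\gamma\ \text{ for all }v\in T_yY.
\]
If $\rho(\gamma)$ has infinite order, then $\mathfrak k_\gamma\neq0$.
\end{claim}
\begin{proofclaim}
Put $T=T_{\rho(\gamma)}$. On a small connected neighborhood $Y'$ of $y$ in $Y$, choose representatives $\rho_z$ depending analytically on $z\in Y'$, with $\rho_y=\rho$. We may assume that $\gamma$ is good for each of them. By regularity, we can write
\[
\rho_z(\gamma)=u(z)\,t(z)\,u(z)^{-1},
\]
where $u\colon Y'\to\G$ and $t\colon Y'\to T$ are analytic and $u(y)=1$. After conjugating $\rho_z$, we may assume $u=1$. Since $Y'\subset\E$, the map $t$ takes values in the compact torus $T^c$.

Let $K\subset T^c$ be the closed subgroup generated by $t(Y')$, and let $\mathfrak k_\gamma$ be its Lie algebra. Then $\mathfrak k_\gamma\neq0$ if $\rho(\gamma)$ has infinite order. Also $v_\gamma=dt(v)\,t(y)^{-1}\in\mathfrak k_\gamma$ for all $v\in T_yY$.

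If a character $\chi$ of $T^c$ is nontrivial on $K$, then $\{\chi\circ t=1\}$ is a proper analytic subset of $Y'$. There are countably many characters. By Baire's theorem, $t(z)$ therefore generates a dense subgroup of $K$ for a dense set of points $z\in Y'$.

Let $F\colon Y'\times K\to X$ send $(z,s)$ to the twist of $\rho_z$ by $s$. For $z$ in this dense set, $F(z,s)$ is a limit of points $\tau_\gamma^kz$, so it lies in $Z$. By continuity, the whole image of $F$ lies in $Z$. The image of the differential of $F$ at $(y,1)$ is $T_yY+\tw_\gamma(\mathfrak k_\gamma)$. If this space were larger than $T_yY$, then $F$ would embed a small analytic manifold of dimension greater than $\dim Y$ into $Z$. This contradicts the choice of $Y$.
\end{proofclaim}

\begin{claim}\label{claim:open}
The submanifold $Y$ is open in $X_\R$.
\end{claim}
\begin{proofclaim}
By Lemma~\ref{lem:irrational}, Claim~\ref{claim:subspace} and the injectivity of $\tw_\gamma$, there is a nonzero $v\in T_yY$. If $Y$ is not open, then the complex span of $T_yY$ is a proper subspace of $T_yX$. So some nonzero $w\in T_yX$ is $\omega$-orthogonal to $T_yY$. For every good $\gamma$, the vector $\tw_\gamma(v_\gamma)$ lies in $T_yY$ by Claim~\ref{claim:subspace}. Formula~\eqref{eq:duality} gives
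\[
\langle v_\gamma,w_\gamma\rangle=\pm\,\omega(\tw_\gamma(v_\gamma),w)=0 .
\]
This contradicts Lemma~\ref{lem:transverse}.
\end{proofclaim}

The interior of $Z$ in $X_\R$ is thus nonempty. It meets the orbit of $x$ and is invariant, so it contains $x$. We have shown that every point of $\E$ is interior to its own orbit closure.

Applying this to each point of $Z$, we see that $Z$ is open and closed in $X_\R$. It is therefore a union of real components, and each of them meets the orbit of $x$.
\end{proof}

\begin{cor}\label{cor:E}
The set $\E$ is a union of real components. It coincides with the set of totally elliptic points of $X$.
\end{cor}
\begin{proof}
The first assertion follows from Theorem~\ref{thm:closure}. Totally elliptic points lie in $\E$ by definition. Conversely, let $M\subset\E$ be a real component and let $\delta$ be a simple closed curve. One side of $\delta$ contains at least $n/2>2N$ punctures. By Lemma~\ref{lem:count}, this side is dense for all points in a dense subset of $M$. The image of $\delta$ has unitary spectrum at these points, hence on all of $M$.
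\end{proof}

\section{Boundedness via Higgs bundles}\label{sec:bounded}

\subsection{Overview}
This section proves the following statement.

\begin{thm}\label{thm:bounded}
A real component that consists of totally elliptic representations is bounded.
\end{thm}

Tholozan--Toulisse construct compact components by forcing Higgs fields to be nilpotent~\cite{TT}. We use this relation in the opposite direction, on subsurfaces.

\subsection{Scaling the Higgs field}
We need the following form of non-abelian Hodge theory. The correspondence and its functorial properties are due to Simpson~\cite{Si}. Energy minimizers exist by Corlette~\cite{Co}, and they agree with Simpson's metrics by the uniqueness theorem of~\cite[Part~5]{Mo07}. Continuity is proved in~\cite[Chapter~10]{Mo06}.

\begin{thm}[Corlette, Simpson, Mochizuki]\label{thm:NAH}
Let $S$ be a hyperbolic Riemann surface of finite type. Let $\mathcal L$ be the category of semisimple complex linear representations of $\pi_1S$ whose peripheral monodromies are diagonalizable with eigenvalues of modulus one.
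\begin{enumerate}
\item Every $r\in\mathcal L$ admits an equivariant harmonic map to the space of Hermitian metrics that has finite energy and minimizes energy among equivariant maps. This map determines a parabolic Higgs bundle $(E,\Phi)$, and its energy is a universal multiple of $\int_S|\Phi|^2$.
\item For $t>0$, the pair $(E,t\Phi)$ is the parabolic Higgs bundle of some $r_t\in\mathcal L$ with the same peripheral conjugacy classes as $r$. The assignment $r\mapsto r_t$ is a tensor autoequivalence of $\mathcal L$ that commutes with complex conjugation.
\item The character of $r_t$ depends continuously on $t$.
\end{enumerate}
\end{thm}

\begin{lem}\label{lem:scaling}
Let $G$ be a real form of $\G$, and let $r\colon\pi_1S\to G\subset\GL(\g)$ be Zariski dense with nontrivial elliptic peripheral monodromy. The representations $r_t$, $t\geq1$, can be chosen to form a continuous path of representations into $G$ that starts at $r$ and has constant peripheral classes.
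\end{lem}
\begin{proof}
By (2) and Tannaka duality, the Zariski closure of the image of $r_t$ is conjugate to $\G$ in $\GL(\g)$. In particular, $r_t$ is irreducible. By (3), we can therefore choose a continuous path $r_t\colon\pi_1S\to\GL(\g)$ with $r_1=r$.

The space $\Hom_\G(\Lambda^2\g,\g)$ is the line spanned by the Lie bracket. So the $r_t$-invariant elements of $\Hom(\Lambda^2\g,\g)$ form a line that varies continuously with $t$, and its nonzero elements lie in the $\GL(\g)$-orbit of the bracket. After a continuous conjugation, $r_t$ takes values in $\Aut(\g)$. By continuity, it takes values in the identity component $\G$, where it is Zariski dense.

Only finitely many semisimple classes of $\G$ have given eigenvalues, and they are closed. So the peripheral classes of $r_t$ in $\G$ are constant. The traces of $r_t$ are real by (2). Thus $[r_t]$ is a path in one real component, and it lifts to a path of $G$-valued representations by Section~\ref{sec:real}. Finally, the $G$-orbits in the real points of a class of $\G$ are open, so the peripheral classes in $G$ are constant too.
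\end{proof}

\begin{lem}\label{lem:ahlfors}
In the setting of Lemma~\ref{lem:scaling}, suppose that the path $(r_t)_{t\geq1}$ can be chosen in a compact set of representations. Then
\[
|\Tr r(a)|\leq N e^{cL}
\]
for every loop $a$ of hyperbolic length $L$, where $c$ depends only on $N$.
\end{lem}
\begin{proof}
The peripheral monodromies of $r_t$ stay in compact subsets of fixed elliptic classes. So they fix Hermitian metrics that stay in a compact set. Map the cusp neighborhoods to these fixed points, and extend by geodesic interpolation over a triangulation of the compact core. This gives $r_t$-equivariant maps of uniformly bounded energy.

The squared norm of a matrix, for any Hermitian metric, is at least the sum of the squared moduli of its eigenvalues. If $\lambda_1,\dots,\lambda_N$ are the eigenvalues of $\Phi$, then Theorem~\ref{thm:NAH}(1) shows that $t^2\int_S\sum|\lambda_i|^2$ is bounded as $t\to\infty$. Hence $\Phi$ is nilpotent.

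We conclude with a standard estimate, see~\cite[Section~2]{Si}. By the Hitchin equation, the conformal pseudo-metric $|\Phi|^2$ has curvature at most a negative universal multiple of $|[\Phi,\Phi^*]|^2/|\Phi|^4$. A nonzero nilpotent matrix is never normal. By compactness, this ratio therefore has a positive lower bound that depends only on $N$. The Ahlfors--Schwarz lemma now shows that the harmonic map of $r$ is Lipschitz for the hyperbolic metric, with a constant that depends only on $N$. So $r(a)$ moves some Hermitian metric by at most a constant times $L$, which bounds its eigenvalues by $e^{cL}$.
\end{proof}

\subsection{Restricting to subsurfaces}

\begin{proof}[Proof of Theorem~\ref{thm:bounded}]
Let $M$ be the real component. Fix a word $a$ of length at most $N^2$ in the standard generators of $\pi$. By Section~\ref{sec:X}, it is enough to bound $\Tr\rho(a)$ on a dense subset of $M$.

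The word $a$ involves at most $N^2$ peripheral generators, and $n\geq N^2+6N+3$. So we can cut $\Sigma$ along a simple closed curve $\gamma$ into a subsurface $S$ and a punctured disk $D$, with the following properties.
\begin{itemize}
\item The subsurface $S$ contains $a$, all the genus, and more than $2N$ punctures.
\item An arc cuts $D$ into two disks $D'$ and $D''$, each with more than $2N$ punctures.
\end{itemize}
Move the base point to an endpoint of this arc, and let $b$ be the boundary loop of $D'$. Fix a finite-area hyperbolic metric on the interior of $S$.

By Lemma~\ref{lem:count} and Fact~\ref{fact:submersion}, there is a dense set of points $[\rho]\in M$ for which $S$, $D'$, $D''$ are dense and $\rho(\gamma)$ is regular. Fix such a $\rho$, with values in a real form $G$. Note that $\rho(\gamma)$ is elliptic and nontrivial. Consider the representations $r\colon\pi_1S\to G$ that have the prescribed classes at the punctures and satisfy $r(\gamma)=\rho(\gamma)$. Let $\mathcal P$ be the path component of $\rho|_S$ in this space.

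\begin{claim}\label{claim:P}
The set $\mathcal P$ is relatively compact in $\Hom(\pi_1S,G)$.
\end{claim}
\begin{proofclaim}
The product maps~\eqref{eq:product} of $D'$ and $D''$ are submersions at $\rho$. So for every $g$ in a small ball $U\subset G$ around $\rho(b)$, we can deform $\rho|_D$ to a Zariski dense representation $\rho_g\colon\pi_1D\to G$ with
\[
\rho_g(b)=g,\qquad\rho_g(\gamma)=\rho(\gamma).
\]
We can do so continuously in $g$ and without changing the classes at the punctures.

For $r\in\mathcal P$ and $g\in U$, glue $r$ and $\rho_g$ along $\gamma$. The result is joined to $\rho$ by a path of Zariski dense $G$-valued points of $R$. It therefore lies in $M$ and is totally elliptic.

Let $x$ be a simple based loop in $S$. For one choice of sign, $x^{\pm1}b$ is homotopic to a simple closed curve. Hence
\[
|\Tr(r(x)^{\pm1}g)|\leq N\qquad\text{for all }r\in\mathcal P,\ g\in U.
\]
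The set $U$ is Zariski dense in $\G$, so it spans $\End(\g)$. Thus $r(x)^{\pm1}$ is bounded on $\mathcal P$. Its inverse is bounded too, as its determinant is one. Finitely many such loops $x$ generate $\pi_1S$.
\end{proofclaim}

Apply Lemma~\ref{lem:scaling} to $r=\rho|_S$. After a continuous conjugation in $G$, the path satisfies $r_t(\gamma)=\rho(\gamma)$, so it lies in $\mathcal P$. Claim~\ref{claim:P} and Lemma~\ref{lem:ahlfors} give $|\Tr\rho(a)|\leq Ne^{cL}$, where $L$ is the length of a fixed representative of $a$ in $S$. This bound does not depend on $\rho$.
\end{proof}

\section{Invariant measures}\label{sec:measures}

\subsection{Overview}
We prove that bounded real components have finite volume and that orbit closures in $\E$ carry no other invariant probability measure. We then assemble the results of the introduction.

\subsection{Existence and uniqueness}

\begin{lem}\label{lem:finite}
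A bounded real component $M$ has finite Goldman measure.
\end{lem}
\begin{proof}
By Section~\ref{sec:X}, $M$ is the image of a relatively compact semialgebraic subset of $R$. Choose a semialgebraic section over $M$ with values in this subset. Its image is a bounded semialgebraic set of dimension $\dim M$, so it has finite Hausdorff measure in that dimension. The pullback of $\omega$ is bounded on it, because it extends to the source of~\eqref{eq:product}, which is closed. The section is smooth outside a null set, and the lemma follows.
\end{proof}

The next argument follows the scheme used for $2\times2$ matrices in~\cite{CDM,BoM}.

\begin{lem}\label{lem:unique}
Let $Z$ be the orbit closure of a point of $\E$. Every invariant probability measure $\nu$ on $Z$ is a multiple of the Goldman measure.
\end{lem}
\begin{proof}
We first discard subvarieties.

\begin{claim}\label{claim:null}
Every nowhere dense subvariety of $X$ is $\nu$-null.
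\end{claim}
\begin{proofclaim}
Otherwise, choose an irreducible subvariety $V$ with $\nu(V)>0$ and of minimal dimension. It is nowhere dense. Distinct translates of $V$ have equal measure and meet in null sets, so there are finitely many of them. Their union is closed and invariant, and it meets $Z$. By Theorem~\ref{thm:closure}, it contains a real component. This is impossible by Section~\ref{sec:real}.
\end{proofclaim}

Let $\gamma$ be a separating simple loop, and let $Z_\gamma\subset Z$ be the open set where it is good. Take $[\rho]\in Z_\gamma$ with real form $G$, and put $g=\rho(\gamma)$. The involution defining $G$ preserves $T_g$ and permutes the roots. The numbers $\alpha(g)$ are distinct and have modulus one, so it sends each root to its inverse. Hence $T_g\cap G=T_g^c$.

For $k\geq1$, define $\xi_k(g)\in\tor_g$ by
\[
\langle\xi_k(g),\eta\rangle=\sum_\alpha\alpha(g)^k\,d\alpha(\eta)\qquad\text{for all }\eta\in\tor_g.
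\]
These vectors lie in the Lie algebra of $T_g^c$, and they span it by the Vandermonde determinant. Twisting by $\exp(t\,\xi_k(\rho(\gamma)))$ defines a flow $\Psi^t_{\gamma,k}$ on $Z_\gamma$. By~\eqref{eq:duality}, it is the Hamiltonian flow of $\pm\frac1k\Tr\rho(\gamma^k)$, so it preserves the Goldman measure.

\begin{claim}\label{claim:flows}
The flows $\Psi^t_{\gamma,k}$ preserve the restriction of $\nu$ to $Z_\gamma$.
\end{claim}
\begin{proofclaim}
The conjugates of the kernel of a nontrivial character of a maximal torus lie in a proper subvariety of $\G$. By Fact~\ref{fact:submersion} and Claim~\ref{claim:null}, $\rho(\gamma)$ therefore generates a dense subgroup of $T^c_{\rho(\gamma)}$ for $\nu$-almost every $[\rho]\in Z_\gamma$.

Let $\varphi$ be continuous with compact support in $Z_\gamma$. Let $\bar\varphi([\rho])$ be its average over the twists of $\rho$ by $T^c_{\rho(\gamma)}$. By Weyl's theorem, the Birkhoff averages of $\varphi$ under $\tau_\gamma$ converge almost everywhere on $Z_\gamma$ to $\bar\varphi$. Hence $\int\varphi\,d\nu=\int_{Z_\gamma}\bar\varphi\,d\nu$. The functions $\varphi$ and $\varphi\circ\Psi^t_{\gamma,k}$ have the same average $\bar\varphi$, so they have the same integral.
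\end{proofclaim}

At each $x\in Z$, the generators of the flows defined near $x$ span $T_xZ$. Otherwise, some nonzero $w\in T_xX$ would be $\omega$-orthogonal to all of them. By~\eqref{eq:duality}, we would have $w_\gamma=0$ for every good $\gamma$, contrary to Lemma~\ref{lem:transverse}.

Write $\nu$ as a distribution $u$ times the Goldman measure. By Claim~\ref{claim:flows}, $u$ is annihilated near each point by vector fields that span the tangent space. So $u$ is locally constant. It is constant because $\PMod(\Sigma)$ permutes the components of $Z$ transitively.
\end{proof}

\subsection{Finishing the proofs}

\begin{proof}[Proof of Theorems~\ref{thmA} and~\ref{thmB}]
By Corollary~\ref{cor:E}, condition (1) means that $[\rho]\in\E$. Lemma~\ref{lem:escape} gives (2)$\Rightarrow$(1). Together with Poincar\'e recurrence for the countably many Dehn twists, it also shows that every invariant probability measure is carried by the closed set $\E$. This gives (3)$\Rightarrow$(1). Corollary~\ref{cor:E} and Theorem~\ref{thm:bounded} give (1)$\Rightarrow$(4).

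A bounded real component has finitely many translates, and they are all bounded. This gives (4)$\Rightarrow$(2). With Lemma~\ref{lem:finite}, it also gives (4)$\Rightarrow$(3). Theorem~\ref{thmA} is proved.

The set $\E$ is thus the disjoint union of the finitely many sets $Z$ of Theorem~\ref{thmB}. An ergodic invariant probability measure is carried by one of them. The remaining assertions are Theorem~\ref{thm:closure} and Lemmas~\ref{lem:finite} and~\ref{lem:unique}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{corC}]
Let $Y$ be the connected component of $[\rho]$. It is a stratified symplectic space~\cite{GHJW}, so it has a unique open stratum, which is connected and dense~\cite[Section~5]{SL}. Since $\rho$ has trivial centralizer, this stratum consists of the points with trivial centralizer.

By Lemma~\ref{lem:count} with $m=n\geq2N+2$, the points of the stratum that are not Zariski dense form a semialgebraic subset of codimension at least two. So the Zariski dense part of $Y$ is connected and dense in $Y$. It lies in the orbit closure of $[\rho]$ by Theorem~\ref{thm:closure}.

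Finally, each Dehn twist preserves $Y$. Indeed, every element of $G$ lies on a one-parameter subgroup, and twisting along that subgroup joins a point to its image.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{corD}]
A proper nonzero invariant subspace would give a forbidden relation among the $\theta_{jk}$, by taking determinants. So all the representations are irreducible. Each peripheral element generates a Zariski dense subgroup of a maximal torus. Since these elements generate the image, its Zariski closure is connected, irreducible and of maximal rank. It is therefore $\GL_{p+q}\C$.

Projectivization thus defines a local homeomorphism from the relative $\mathrm U(p,q)$-character variety to $X_\R$, for $\G=\PGL_{p+q}\C$. It is injective for two reasons. No peripheral class is preserved by a nontrivial scalar, so the linear lift is unique. The invariant Hermitian form is unique up to a real scalar, and its sign is fixed by the first peripheral class.

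A compact component $Y$ is therefore identified with a bounded real component. Its points are totally elliptic by Theorem~\ref{thmA}. An element of $\mathrm U(p,q)$ whose eigenvalues have modulus one lies on a one-parameter subgroup, so Dehn twists preserve $Y$ as in the previous proof. Theorem~\ref{thmB} now applies with $Z=Y$.
\end{proof}

\end{document}
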